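\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\title{Only finitely many crossing changes lower the genus of a hyperbolic knot by at least 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a hyperbolic knot of genus $g$. We show that, up to isotopy, only finitely many crossing changes turn $K$ into a knot of genus at most $g-2$. The resulting knot is not prescribed. When $K$ is fibered, the number of such crossing changes is at most $2(4g-2)^2$, a bound that depends on the genus alone.
\end{abstract}

\section{Introduction}

A crossing circle for a knot $K\subset S^3$ is the boundary of a disk that meets $K$ in two points of opposite sign. A crossing change is a $\pm1$ surgery on a crossing circle. Two crossing changes are identified if the coefficients agree and the circles are isotopic in $S^3-K$. Call a crossing change \emph{steep} if it lowers the genus by at least two. The closest earlier results are these.

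(1) Lackenby [La] proved finiteness theorems for $\pm1/q$ surgeries on crossing circles with $q\ge2$. For example, only finitely many of them unknot a given knot. His method does not apply to $q=1$.

(2) Coward and Lackenby [CL] showed that a knot of genus one has at most two unknotting crossing changes, and conjectured finiteness in every genus. Coward [Co] studied all genus reducing crossing changes by means of circular Heegaard splittings.

We treat all steep crossing changes at once, whatever knots they produce.

{\bf Theorem 1.} \ A hyperbolic knot admits only finitely many steep crossing changes.

{\bf Theorem 2.} \ A fibered hyperbolic knot of genus $g$ admits at most $2(4g-2)^2$ steep crossing changes.

{\bf Comments on Theorems 1 and 2.}

{\bf 1.} \ A hyperbolic knot of genus $g$ therefore has only finitely many neighbors of genus at most $g-2$ in the Gordian graph. For $g\ge2$ every unknotting crossing change is steep, so Theorem 2 gives a higher genus counterpart, for fibered knots, of the numerical bound in (2).

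{\bf 2.} \ We turn a steep crossing change into a 2-handle addition. This is studied with the signed labels and the parity rule that Zhang, Qiu and Li [ZQL] introduced for reducing handle additions. As in their paper, one has to separate genuine Scharlemann cycles from faces whose corners leave the handle. The outermost arc arguments of Section 5 are modeled on Jaco's handle addition lemma [Ja]. The first step of Section 6 is close to Kobayashi's analysis of fiber surfaces [Ko]; see also [BIRS].

{\bf 3.} \ We prove nothing about satellite knots, or about crossing changes that lower the genus by exactly one. We obtain no bound in terms of the genus for non-fibered knots, and we do not claim that the bound in Theorem 2 is sharp.

\section{A handle addition}

Throughout, $K$ is hyperbolic of genus $g$, and $K'$ is obtained from $K$ by a steep crossing change. Thus $g\ge2$.

For a Seifert surface $S$, let $Y=S^3-\mathrm{int}(S\times I)$, and let $S^-$ and $S^+$ be the two copies of $S$ in $\partial Y$. A product disk is a properly embedded disk in $Y$ meeting $\partial S\times I$ in two vertical arcs. The following is due to Scharlemann and Thompson [ST, Proposition 3.1]. For this form of it see [Co, Theorem 3.1] and [CL, Theorem 2.3 and Remark 2.4].

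{\bf Lemma 2.1.} \ $K$ has a minimal genus Seifert surface $S$ which is the plumbing of a Hopf band to another surface, and the crossing change untwists this band. The plumbing gives a product disk $E$ meeting $S^-$ in an arc $a$ and $S^+$ in an arc $a'$. Viewed in $S$, these arcs have the same endpoints and disjoint interiors, and $a'$ approaches $a$ from opposite sides at the two ends. The crossing circle is isotopic to $\partial(a\times I)$ and to $\partial(a'\times I)$, pushed into $Y$. \hfill$\Box$

In particular $S$ and $a$ determine the crossing change. Orient $a$ and $a'$ from an endpoint $p_1$ to the other endpoint $p_2$. Orient $S$ so that $a'$ leaves $p_1$ on the left of $a$ and reaches $p_2$ on the right of $a$. This convention is unaffected if both arcs are reversed.

Let $R=S^--\mathrm{int}\,N(\partial S\cup a\cup a')$. It has genus $g-1$, and it is the other plumbing summand cut along the plumbing arc. Once the Hopf band is untwisted, its two edges can be lowered onto that summand. So we may take $K'=\partial R$.

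Let $Z$ be $Y$ cut along $E$, and let $\Sigma$ be the closure of $\partial Z-R$. Up to a collar, $\Sigma$ consists of
\begin{itemize}
\item the surface $S_0$ obtained by cutting $S^+$ along $a'$, and
\item the band $B=N(a')\subset S^-$.
\end{itemize}
The feet of $B$ are the corner of $S_0$ at $p_1$ on the left of $a'$, and the corner at $p_2$ on the right of $a'$. The genus of $\Sigma$ is $g$.

Let $\kappa$ be the arc in $S_0$ that starts at the first foot, follows the left side of $a'$ to $p_2$, returns along $a$ to $p_1$, and follows the right side of $a'$ to the second foot. Let $c\subset\Sigma$ be the union of $\kappa$ and the core of $B$. It is non-separating. Let $V$ be obtained by attaching a 2-handle $h$ to $Z$ along $c$.

{\bf Lemma 2.2.} \ $V$ is the exterior of $R$ in $S^3$.

{\bf Proof.} \ The complement of $Z$ is $(S\times I)\cup N(E)$. Regard $S\times I$ as $R\times I$ together with two 1-handles, with cocores $a\times I$ and $a'\times I$. Push the copy of $a$ in $S^-$ to its left, and the copy of $a'$ in $S^+$ to its right. Now the boundary of each cocore crosses $\partial E$ exactly once, at $p_1$.

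Band the two cocores together along the short arc of $\partial E$ between these crossings. This gives a disk $D$ that misses $\partial E$. Its boundary runs along $a'\subset S^-$, the left side of $E$, $a\subset S^+$, and the right side of $E$. So $\partial D=c$. Cutting $S\times I$ along $D$ leaves $R\times I$ with one 1-handle, which $N(E)$ cancels. Hence the complement of $Z\cup N(D)$ is a regular neighborhood of $R$. \hfill$\Box$

Write $\partial V=R\cup\hat\Sigma$. The surface $\hat\Sigma$ is obtained from $\Sigma-N(c)$ by adding the two end disks of $h$, which we call \emph{scars}. The cocore $b$ of $h$ joins the two scars.

{\bf Lemma 2.3.} \ (1) Every Seifert surface for $K'$ in $Z$ has genus at least $g-1$.

(2) $V$ contains a Seifert surface for $K'$ of genus at most $g-2$.

(3) If two compressing disks for $\Sigma$ in $Z$ are disjoint, then their boundaries are parallel, or one bounds a once-punctured torus containing the other.

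{\bf Proof.} \ (1) Adding $N(\partial S\cup a\cup a')\subset S^-$ gives a Seifert surface for $K$ whose genus is larger by one.

(2) $R$ does not have minimal genus. By Gabai [Ga], a Seifert surface whose complementary sutured manifold is taut has minimal genus. So $V$ is not taut, and it contains a Seifert surface of smaller genus than $R$.

(3) Otherwise, compressing $\Sigma$ along both disks and discarding closed components gives a surface of genus at most $g-2$, against (1). \hfill$\Box$

Cut the universal cover of $S$ along the lifts of $a'$. Let $\Omega$ be one of the pieces; it is a universal cover of $S_0$. Let $A'$ be a lift of $a'$ with $\Omega$ on its left. Let $A$ be the lift of $a$ with the same terminal point as $A'$. Let $A''$ be the lift of $a'$ with the same initial point as $A$. Then $\kappa$ lifts to an arc $\tilde\kappa\subset\Omega$ that follows $A'$, then $A$ backwards, then $A''$. The \emph{far side} of $A$ is the side not containing $A'$.

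{\bf Lemma 2.4.} \ Let $\gamma\subset\Sigma-c$ be a simple closed curve that cannot be isotoped off $B$, and let it cross $B$ minimally. Then, for one of the two orientations of $a$, some arc of $\gamma\cap S_0$ lifts to an arc in $\Omega$ from the initial point of $A'$ to the far side of $A$. It ends between the terminal points of $A'$ and $A''$, or at the latter.

{\bf Proof.} \ The curve $\gamma$ runs through $B$ on one side of $c$. The arc $\tilde\kappa$ has $A'$ on its right and $A''$ on its left, and reversing $a$ exchanges their roles. So we may assume that a lift of $\gamma$ enters $\Omega$ at the initial point of $A'$, between $\tilde\kappa$ and $A'$. It cannot cross $\tilde\kappa$, and by minimality it leaves $\Omega$ through a different foot. All other feet that it can reach lie in the stated range. \hfill$\Box$

\section{Labeled graph and parity rule}

A \emph{wall} is a properly embedded disk $P\subset Z$ such that $\varepsilon=\partial P\cap\Sigma$ is a single arc. In this section and the next, $\varepsilon$ meets $c$ minimally and at least once.

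Let $\hat Q\subset V$ be a properly embedded orientable surface with $\partial\hat Q\subset\Sigma-N(c)$. Suppose that it meets $h$ in $q\ge1$ disks parallel to the core, numbered $1,\dots,q$ along $b$. Put $Q=\hat Q\cap Z$, and suppose that $Q\cap P$ consists of arcs. These arcs are the \emph{edges}. They cut $P$ into \emph{faces}, and all their endpoints lie on $\varepsilon$.

Label an endpoint $i$ if it lies on the boundary of the $i$-th disk, and $0$ if it lies on $\partial\hat Q$. Each passage of $\varepsilon$ through $N(c)$ gives a \emph{run} of endpoints, labeled $1,\dots,q$ or $q,\dots,1$. Give these endpoints the sign $+$ in the first case and $-$ in the second.

{\bf Lemma 3.1 (Parity rule).} \ No edge has the same nonzero signed label at both ends.

{\bf Proof.} \ Orient $P$ and $Q$. The curves $\partial P$ and $\partial Q$ meet with opposite signs at the two ends of an edge. They meet with equal signs at two points with the same signed label. \hfill$\Box$

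A \emph{corner} is a subarc of $\varepsilon$ between consecutive endpoints. There are five types.

{\bf Type I:} it joins two points of one run.

{\bf Type II:} it joins two points labeled $0$.

{\bf Type III:} it joins a point labeled $0$ to a run.

{\bf Type IV:} it joins two runs, leaving and re-entering $N(c)$ on the same side.

{\bf Type V:} it joins two runs, leaving and re-entering $N(c)$ on opposite sides.

The two runs joined by a corner of type V have the same sign.

{\bf Lemma 3.2.} \ A corner of type IV, closed up through the adjacent scar, is an essential loop in $\hat\Sigma$.

{\bf Proof.} \ Let $\omega$ be the corner, and let $\sigma$ be that scar. If the loop is trivial, then $\omega$ cuts a disk off $\hat\Sigma-\sigma$. Since $\varepsilon$ meets $c$ minimally, this disk contains the other scar $\sigma'$, and every arc of $\varepsilon-N(c)$ that starts on $\partial\sigma'$ ends on $\partial\sigma$. But $\varepsilon$ meets $\partial\sigma$ and $\partial\sigma'$ equally often, and $\omega$ already uses two points of $\partial\sigma$. This is a contradiction. \hfill$\Box$

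\section{Scharlemann cycles}

A \emph{Scharlemann cycle} is a face with at least two edges such that, for some $1\le i<q$, each edge joins the labels $i$ and $i+1$, each corner is of type I between these labels, and all its labels have the same sign. A face is \emph{one-sided} if it is bounded by one edge and one corner.

{\bf Lemma 4.1.} \ There is a Scharlemann cycle, or a one-sided face whose corner is of type I, II, III or IV.

{\bf Proof.} \ Assume that every one-sided face has a corner of type V. Call a corner \emph{bad} if it is of type II, III or IV.

We first find a non-empty interval $J$ of consecutive endpoints that are joined only to each other, contain no bad corner between them, and begin or end at an end of a run. If no edge passes over a bad corner, take a maximal interval that contains a run and no bad corner. Otherwise take an innermost edge passing over a bad corner. There are endpoints under it, since it does not bound a one-sided face. The bad corners divide these into intervals whose points are joined only to each other. Take one adjacent to a bad corner. It contains no label $0$, since every corner next to such a label is bad.

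All labels in $J$ have the same sign. After reversing $\varepsilon$ or the numbering if necessary, they read $1,\dots,q,1,\dots,q,\dots$ from the start of $J$.

At each corner of type V in $J$, consider the maximal nest of parallel edges centered on it. Let $k\ge0$ be its depth. For $j\le q$, its $j$-th edge joins the labels $q+1-j$ and $j$. Suppose $k>q/2$. If $q$ is odd, Lemma 3.1 is violated. If $q$ is even, the edges of depth $q/2$ and $q/2+1$ bound a Scharlemann cycle. So we may assume that $k\le q/2$ for every nest.

Delete all the nests. The first point of $J$ remains, so some remaining edge $e$ joins two consecutive remaining points. These are not in one run, as $e$ would then cut off a one-sided face of type I. They are not in adjacent runs, as $e$ would then enlarge a nest. So there are runs between them, all entirely deleted. Hence $q$ is even, and every nest under $e$ has depth $q/2$. Now $e$ and the outer edges of these nests bound a Scharlemann cycle with labels $q/2$ and $q/2+1$. \hfill$\Box$

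\section{Curves that avoid walls}

{\bf Lemma 5.1.} \ If $\Sigma$ has a compressing disk in $Z$ that misses $c$, then it has one that misses $c$ and whose boundary can be isotoped off every wall.

{\bf Proof.} \ Let $D$ be such a disk. Suppose that $\partial D$ is trivial in $\hat\Sigma$. Since $V$ is irreducible, $D$ cuts off a ball. This ball contains a scar, hence all of $h$. The surface of Lemma 2.3(2) can be isotoped off the ball and into $Z$, against Lemma 2.3(1).

So $\partial D$ does not bound a once-punctured torus containing $c$. If it bounds a once-punctured torus in which a non-separating curve bounds a disk in $Z$, replace $D$ by that disk. We may thus assume that $\partial D$ bounds no such torus.

Let $P$ be a wall. Isotope $\partial D$ to meet it minimally, and remove closed curves of $D\cap P$ by disk swaps. Suppose $D\cap P\ne\emptyset$. Surgery along an outermost arc in $P$ gives disks $D_1$ and $D_2$, disjoint from $D$, whose boundaries cobound a pair of pants with $\partial D$. By minimality, each $\partial D_i$ is essential and not parallel to $\partial D$. By Lemma 2.3(3), each $\partial D_i$ bounds a once-punctured torus containing $\partial D$. Then $\partial D$ is non-separating, yet it is homologous to a sum of two separating curves. This is impossible. \hfill$\Box$

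{\bf Proposition 5.2.} \ Let $\mathcal P$ be a union of disjoint walls, one of which meets $c$ essentially. Then some simple closed curve in $\Sigma-c$ can be isotoped off $\mathcal P$, but not off $B$.

{\bf Proof.} \ Since $S$ is incompressible, the boundary of a compressing disk for $\Sigma$ cannot be isotoped off $B$. So by Lemma 5.1 we may assume:
\[
\text{no compressing disk for $\Sigma$ in $Z$ misses $c$.}\tag{$*$}
\]
Put $\partial\mathcal P$ in minimal position with $c$, and let $P\subset\mathcal P$ be a wall that meets $c$.

\medskip
{\bf Claim 1.} \ $\hat\Sigma$ is incompressible in $V$.

{\bf Proof.} \ Choose a compressing disk $\hat Q$ minimizing $(q,|Q\cap P|)$ lexicographically. Then $Q\cap P$ has no closed curves, and $q\ge1$ by $(*)$. Apply Lemma 4.1, and let $\Delta$ be the face it provides.

If $\Delta$ is one-sided of type I or III, an isotopy across $\Delta$ lowers $q$. If it is of type II, surgery along $\Delta$ gives two disks of lower complexity, one of them essential. If it is of type IV, surgery along $\Delta$ splits off a disk with smaller $q$, which is essential by Lemma 3.2.

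If $\Delta$ is a Scharlemann cycle, tube $\hat Q$ along $b$ between disks $i$ and $i+1$. The curve $\partial\Delta$ is non-separating on the resulting once-punctured torus. Compressing along $\Delta$ gives a disk with the same boundary and smaller $q$. Each case contradicts minimality. \hfill$\Box$(Claim 1)

\medskip
Now consider pairs $(\hat Q,X)$, where $X\subset\mathrm{int}\,\hat\Sigma$ is a subsurface, $\hat Q\subset V$ is properly embedded, $\partial\hat Q=\partial X$ misses the scars, and
\[
T=(\hat\Sigma-X)\cup\hat Q
\]
is connected of genus at most $g-2$. The closed surface $\hat Q\cup X$ bounds a region in $V$, so $T$ is orientable. Such pairs exist by Lemma 2.3(2). Surgery on $T$ along a disk, followed by discarding closed components, gives another such pair.

\medskip
{\bf Claim 2.} \ There is a pair in which $\hat Q$ misses $h$ and $X$ misses the scars.

{\bf Proof.} \ Minimize $(q,|Q\cap P|)$, so that $Q\cap P$ has no closed curves. Suppose $q\ge1$. If a scar lies in $X$, push the nearest disk of $\hat Q\cap h$ onto it; this lowers $q$. So both scars lie in $T$. Let $\Delta$ be the face given by Lemma 4.1.

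In type I, an isotopy lowers $q$. In type II, we isotope $T$ across $\Delta$ if the corner lies in $X$, and surger $T$ along $\Delta$ if it does not. Either move lowers the complexity.

In the remaining cases, tube $T$ along a subarc of $b$. For types III and IV use the subarc from the relevant scar to the nearest disk. For a Scharlemann cycle use the subarc between disks $i$ and $i+1$. The tubed surface $T^+$ has genus one larger, has smaller $q$, and contains $\partial\Delta$. If $\partial\Delta$ is essential in $T^+$, compressing along $\Delta$ contradicts minimality.

For type III and for a Scharlemann cycle, $\partial\Delta$ has nonzero algebraic intersection with the meridian of the tube, so it is essential. For type IV, suppose that $\partial\Delta$ bounds a disk in $T^+$. The meridian of the tube cuts this disk in two, and one half shows that the loop of Lemma 3.2 is null-homotopic in $V$. This contradicts Claim 1.

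Hence $q=0$. As $b$ misses $\hat Q$, the scars are both in $X$ or both outside it. In the first case $T\subset Z$, against Lemma 2.3(1). \hfill$\Box$(Claim 2)

\medskip
Replace the scars by the annulus $N(c)$. We obtain $X\subset\Sigma-c$ and $Q\subset Z$ such that $T_1=(\Sigma-X)\cup Q$ is connected of genus at most $g-1$, and $c$ is non-separating in $T_1$. By Lemma 2.3(1), any such $T_1$ is incompressible in $Z$. Choose such a pair minimizing $(|\partial X\cap\mathcal P|,|\partial X|)$.

\medskip
{\bf Claim 3.} \ $\partial X$ is essential in $\Sigma$ and misses $\mathcal P$.

{\bf Proof.} \ Suppose a component of $\partial X$ bounds an innermost disk in $\Sigma$. If the disk lies outside $X$, push it into $Z$. If it lies in $X$, swap it with the disk that its boundary bounds in $T_1$; that disk misses $c$. Both moves lower the complexity. So $\partial X$ is essential. By $(*)$ no component of $Q$ is a disk. Therefore no disk in $T_1$ contains a component of $\partial X$.

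In particular, closed curves of $Q\cap\mathcal P$ can be removed by disk swaps in $Q$. Also $\partial X$ meets $\mathcal P$ minimally, since $\partial X$, $c$ and $\partial\mathcal P$ can be put in minimal position simultaneously.

Suppose an outermost arc of $Q\cap\mathcal P$ cuts off a disk $\Delta\subset\mathcal P$, and put $\omega=\Delta\cap\Sigma$. If $\omega\subset X$, isotoping $T_1$ across $\Delta$ shrinks $X$ and lowers $|\partial X\cap\mathcal P|$. Otherwise $\partial\Delta$ bounds a disk in $T_1$. This disk meets $\partial X$ in a single arc, so $\omega$ is parallel into $\partial X$ in $\Sigma$. Both cases are impossible. \hfill$\Box$(Claim 3)

\medskip
Suppose finally that every component of $\partial X$ can be isotoped off $B$. Then we may assume that $\partial X$ misses both $B$ and $c$. As $B$ meets $c$, it lies outside $X$, and so $X\subset S_0$.

The surface $(S^+-X)\cup Q$ is obtained from $T_1$ by removing $B$ and regluing along $a'$. It is connected, and its Euler characteristic is $\chi(T_1)\ge\chi(S)+2$. This contradicts the minimality of the genus of $S$. So some component of $\partial X$ is the required curve. \hfill$\Box$

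\section{Proof of Theorem 2}

Let $K$ be fibered. Then $S$ is the fiber, and $a'=f(a)$, where $f$ is the monodromy, fixed on $\partial S$. Put $\alpha=a'$. It is disjoint from $f^{\pm1}(\alpha)$, apart from endpoints. All the arcs $f^n(\alpha)$ give the same crossing change, so we must count $f$-orbits of such arcs.

Replace $\partial S$ by a cusp, and let $\phi$ be the pseudo-Anosov representative of $f$, with dilatation $\rho$. Call the leaves that $\phi$ stretches \emph{horizontal}, and those it contracts \emph{vertical}. Each foliation has $k$ prongs at the cusp, and $k\le4g-2$ by the Euler--Poincar\'e formula.

We use the following standard facts (see [FLP], [CB]). A prong contains no further singular point. Horizontal and vertical leaves have different endpoints at infinity, apart from cusps. If a lift of $\phi$ fixes a cusp $o$ and another point at infinity, then it fixes every prong at $o$. Its other fixed points at infinity are then the ends of these prongs, attracting for the horizontal ones and repelling for the vertical ones.

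Let $A'$ run from the cusp $o$ to the cusp $o'$. Let $x$ and $y$ be the lifts of $f$ that fix pointwise the boundary lines corresponding to $o$ and $o'$. Thus $A=y^{-1}A'$, and $xA'$ is the lift of $f(\alpha)$ with the same initial point as $A'$. Order the interval at infinity on the left of $A'$ from $o'$ to $o$.

\medskip
{\bf Claim 1.} \ For one orientation of $\alpha$ we have $o'<xo'<y^{-1}o$.

{\bf Proof.} \ Cut $S^-$ along $a$. Choose $2g-1$ disjoint arcs in this surface that miss $a'$ and cut it into a disk; one of them is parallel to $a'$. Their products with $I$ are disjoint walls. These walls cut $\Sigma$ into an annulus, whose core $\gamma$ is the union of $f(\alpha)\subset S_0$ and the core of $B$.

If no wall meets $c$ essentially, then $c$ is isotopic to $\gamma$. Otherwise the curve of Proposition 5.2 is isotopic to $\gamma$. In both cases $\gamma$ can be isotoped off $c$, so Lemma 2.4 applies to it. Thus $xA'$ ends on the far side of $A$, no later than the terminal point of $A''$. Since $a'$ is essential and $f$ fixes no essential arc, the inequalities follow. \hfill$\Box$(Claim 1)

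\medskip
{\bf Claim 2.} \ A horizontal prong at $o$ crosses a vertical prong at $o'$, and $\phi$ fixes all prongs at the cusp.

{\bf Proof.} \ The arcs $xA'$ and $y^{-1}xA'$ are lifts of $f(\alpha)$ and $\alpha$, so they do not cross. The first joins $o$ to $xo'$. The second starts at $y^{-1}o$, which lies between these points. Hence $y^{-1}(xo')\ge xo'$. So the points $y^{-m}o$ decrease to a limit $\eta$, and all are greater than $xo'$.

For each $m\ge1$, the arc $y^{-m}A'$ joins $y^{-m}o$ to $o'$ and does not cross its image under $x$. That image ends at $xo'$, which lies between $o'$ and $y^{-m}o$. Hence $x(y^{-m}o)\le y^{-m}o$. So the points $x^no'$ increase to a limit $\xi\le\eta$.

Now $\xi$ is an attracting fixed point of $x$, and $\eta$ is a repelling fixed point of $y$. So $\xi$ is the end of a horizontal prong at $o$, and $\eta$ is the end of a vertical prong at $o'$. Then $o'<\xi<\eta<o$, and the two prongs cross. \hfill$\Box$(Claim 2)

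\medskip
Fix a horizontal prong and a vertical prong at the cusp of $S$. Describe a crossing point of the two by $z=(s,t)$, its distances from the cusp along them. Then $\phi(z)=(\rho s,t/\rho)$. Let $L_z$ be the path that runs out to $z$ horizontally and returns vertically. Call $z$ \emph{good} if $L_z$ is homotopic to a simple arc that is disjoint from its image under $\phi$. By Claim 2, $\alpha$ is homotopic to $L_z$ for a good point $z$ of one of the $k^2$ pairs of prongs.

\medskip
{\bf Claim 3.} \ Let $z=(s,t)$ be good, and let $(s',t')$ be a crossing point of the same prongs with $t'<t$.

(1) It is impossible that $s'<s$.

(2) If $s'<\rho s$, then $(s',t')=(\rho s-s,\ t-t/\rho)$.

{\bf Proof.} \ Take a lift $H\cup U$ of $L_z$, with horizontal leg $H$ and vertical leg $U$. Take a lift $H'\cup U'$ of $L_z$ in case (1), or of $L_{\phi(z)}$ in case (2), such that $H'$ crosses $U$ over $(s',t')$. The crossing is interior to both legs.

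In the universal cover with its cusps added, there are no bigons or triangles with horizontal and vertical sides, by the Gauss--Bonnet formula. So $H\cap H'=U\cap U'=\emptyset$, and $H'$ meets $U$ only once. Since $z$ is good, the endpoints of the two paths do not link. Therefore $U'$ meets $H$, possibly at a common cusp. The four legs bound a quadrilateral, which is a Euclidean rectangle by Gauss--Bonnet. The turning points of the two paths are opposite vertices of it.

In case (1), the deck transformation taking $H\cup U$ to $H'\cup U'$ maps this rectangle to itself. It then has a fixed point, which is impossible.

In case (2), the rectangle has width $w=\rho s-s'$ and height $v=t-t'$. The point $U'\cap H$ has coordinates $(s-w,\ t/\rho-v)$. By (1) it is not a crossing point, so it is the cusp. Thus $w=s$ and $v=t/\rho$. \hfill$\Box$(Claim 3)

\medskip
Let $z=(s,t)$ and $z'=(s',t')$ be good points of the same pair of prongs, in different $\phi$-orbits. Move $z'$ in its orbit so that $s<s'<\rho s$. Claim 3(1), applied to $z'$, gives $t'<t$. By Claim 3(2), $z'$ is then determined by $z$.

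So each pair of prongs has at most two orbits of good points. The number of steep crossing changes is at most $2k^2\le2(4g-2)^2$. \hfill$\Box$(Theorem 2)

\section{Proof of Theorem 1}

By Theorem 2 we may assume that $K$ is not fibered. Suppose it has infinitely many steep crossing changes. A hyperbolic knot has only finitely many minimal genus Seifert surfaces up to isotopy [Wi]. So one surface $S$ carries infinitely many pairwise non-isotopic arcs $a_n$ as in Lemma 2.1, with companions $a_n'$.

By the characteristic submanifold theorem [JS], there is a product $W\times I\subset Y$, containing $\partial S\times I$, into which every product disk can be isotoped. Here $W\subset S^-$ is a connected essential subsurface, and the other end of the product is its image under an embedding $f\colon W\to S^+$ that fixes $\partial S$. Then $a_n\subset W$ and $a_n'=f(a_n)$. As $K$ is not fibered, $W\neq S$.

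Give $S$ a complete hyperbolic metric in which $\partial S$ is a cusp. Take the arcs and the frontiers of $W$ and $f(W)$ to be geodesic. Pass to a subsequence so that $a_n$ converges in the Hausdorff topology to a geodesic lamination $\Lambda$ in $W$. Then $a_n'$ converges to $f(\Lambda)$. Since the $a_n$ are distinct, the finite set of compact minimal sublaminations of $\Lambda$ is not empty.

\medskip
{\bf Claim 1.} \ There is no cyclic sequence $\lambda_1,\dots,\lambda_m$ of compact minimal laminations in $W$ with $f(\lambda_i)=\lambda_{i+1}$ in $S$. No essential arc in $W$ is fixed by $f$.

{\bf Proof.} \ Otherwise, consider the subsurfaces filled by the $\lambda_i$, or by the arc together with $\partial S$. They lie in $W\ne S$. Their boundaries give a cyclic sequence of essential, non-peripheral curves $\gamma_i\subset W$ with $f(\gamma_i)$ isotopic to $\gamma_{i+1}$.

The annuli $\gamma_i\times I$ join up to give a map of a torus into the knot exterior. It is $\pi_1$-injective, because $\gamma_1$ is nontrivial and a dual curve has nonzero linking number with $K$. So $\gamma_1$ is parabolic. But a minimal genus Seifert surface has no accidental parabolics [Fe]. \hfill$\Box$(Claim 1)

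\medskip
By Claim 1, some compact minimal sublamination $\lambda$ of $\Lambda$ is not contained in $f(\Lambda)$. Since $a_n$ and $a_n'$ do not cross, $\lambda$ is disjoint from $f(\Lambda)$. Choose a short geodesic arc $\tau\subset W$, meeting $\lambda$ transversely, that misses $a_n'$ for all large $n$.

The number of points of $a_n\cap\tau$ tends to infinity. So we can choose $u_n\in a_n\cap\tau$, neither first nor last along $\tau$, whose distance along $a_n$ from both ends tends to infinity. Distances from the ends are measured from a fixed horocycle. On either side of $u_n$, take the subarc of $\tau$ reaching to the next point of $a_n$. The interiors of these two arcs miss $a_n\cup a_n'$.

Isotope the product structure so that $E=a_n\times I$. The two arcs, multiplied by $I$, are then disjoint walls in $Z$. Call their union $\mathcal P$. For either orientation of $a_n$, one of these walls meets $S_0$ in an arc that starts on the left of $a_n'$, at $f(u_n)$. Lift it to an arc $\delta\subset\Omega$ from $A'$ to another lift of $a_n'$.

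\medskip
{\bf Claim 2.} \ For large $n$, the arc $\delta$ can be isotoped off $A$, with its ends sliding along the lifts of $a_n'$.

{\bf Proof.} \ Apply deck transformations so that $A$ ends at a fixed cusp and crosses a fixed compact arc of a horocycle there. Then $A'=\tilde f(A)$, where $\tilde f$ is the lift of $f$ that fixes the corresponding boundary line pointwise. After passing to a subsequence, $A$ converges to a geodesic $r$ issuing from that cusp, and $A'$ converges to $\tilde f(r)$.

If $\tilde f(r)=r$, then $r$ projects to an arc fixed by $f$, or it accumulates on a finite family of minimal laminations that is invariant under $f$. Claim 1 excludes both. So $r$ and $\tilde f(r)$ diverge.

The arc $\tau$ has fixed length and $\tilde f$ is a quasi-isometry. Hence $\delta$ is isotopic to a geodesic segment of bounded length, starting at a point of $A'$ whose distance from the terminal end tends to infinity. The distance from this point to $A$ also tends to infinity. So the segment misses $A$ for large $n$. \hfill$\Box$(Claim 2)

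\medskip
Fix $n$ so large that Claim 2 holds for both orientations of $a_n$. For each of them, $\delta$ separates the initial point of $A'$ from the far side of $A$.

Let $\gamma\subset\Sigma-c$ be any simple closed curve that cannot be isotoped off $B$. The arc given by Lemma 2.4 joins the two sides of $\delta$. In the universal cover of $\Sigma$, the lift of $\gamma$ containing this arc never returns to $\Omega$, so its two ends are separated by $\delta$. Thus $\gamma$ meets $\mathcal P$ essentially.

Taking $\gamma$ parallel to $c$ shows that $\mathcal P$ satisfies the hypothesis of Proposition 5.2. But we have just shown that no curve satisfies its conclusion. This contradiction proves the theorem. \hfill$\Box$(Theorem 1)

\end{document}
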